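\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{prb}{Problem}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\mb}{\mathbf}

\begin{document}

\title{The tetrahedron is not a pessimal packing shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Triangles have the lowest lattice packing density, and the lowest translative packing density, of all convex domains. We show that both statements fail for the tetrahedron. It is not even a local minimum of either density: there are convex polytopes, arbitrarily close to it, all of whose packings by translates have density less than $18/49$. Among cones, on the other hand, the tetrahedron is the unique global minimum of both densities. This confirms a guess of A.~Bezdek and W.~Kuperberg.
\end{abstract}

\maketitle

\section{Introduction}

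Let $K\subseteq\mathbb R^n$ be a convex body. A set $\Xi\subseteq\mathbb R^n$ is \emph{admissible} for $K$ if the translates $K+\mb x$, $\mb x\in\Xi$, have disjoint interiors. Equivalently, no difference of two distinct points of $\Xi$ is interior to $K-K$. A periodic set $\Xi$ has a \emph{mean volume} $d(\Xi)$, the volume per point, and the packing it produces has density $\vol(K)/d(\Xi)$. The supremum over periodic admissible sets is the translative packing density $\delta_T(K)$; allowing nonperiodic sets does not change it. The supremum over admissible lattices is $\delta_L(K)$. Both functions are continuous and affinely invariant, so they attain their minima \cite{Macbeath}. The following question is raised by A.~Bezdek and W.~Kuperberg \cite{BK} and is part of Problem~1 of Kallus \cite{Kallus}.

\begin{prb}Which convex bodies minimize $\delta_L$ and $\delta_T$?\end{prb}

In the plane the two functions coincide \cite{Rogers}, and F\'ary proved that triangles are the only minimizers \cite{Fary}. In three dimensions the natural candidate is the tetrahedron $\Delta$, which has the largest difference body for its volume \cite{RS}. Groemer found a lattice packing of $\Delta$ of density $18/49=0.3673\ldots$ \cite{Groemer}, and Hoylman proved that no lattice does better \cite{Hoylman}. Zong conjectured that no translative packing does better and proved $\delta_T(\Delta)<0.3841$ \cite{Zong}. This bound was lowered to $0.3745\ldots$ in \cite{DGOV}. Bezdek and Kuperberg suggested that $18/49$ is the minimum of $\delta_L$ among cones \cite[Section 6]{BK}.

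In related problems, the natural candidates have passed every local test. Among centrally symmetric bodies, the smoothed octagon \cite{Nazarov} and the three-dimensional ball \cite{KallusBall} are local minima of $\delta_L$, and Xue has announced that the former is the global minimum \cite{Xue}. The regular heptagon is a local minimum of the double-lattice packing density \cite{Kallus}.

In this paper we show that the tetrahedron fails the local test. Push the middle third of each edge outward by a factor $1+\eta$, leaving the vertices fixed. Then both $\delta_L$ and $\delta_T$ become
\[\tfrac{18}{49}\bigl(1-\tfrac{\eta}{84}+o(\eta)\bigr)\]
(Theorem \ref{main}). The mechanism is a linear dependence among the contact constraints of Groemer's lattice, which lets the edge--edge contacts carry a large share of the load. We also show that every cone other than a tetrahedron has $\delta_L>18/49$ (Theorem \ref{cones}).

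To control packings that are not lattices, we first prove a local inequality for $\Delta$ and identify its cases of near equality. We measure empty space along lines and average over the three coordinate directions, an idea taken from Zong's method of shadows \cite{Zong}. The proofs use no computer calculation.

\section{The regular tetrahedron}

Let $\Delta$ have the vertices $\mb v_0=(3,3,3)$, $\mb v_1=(3,-3,-3)$, $\mb v_2=(-3,3,-3)$, $\mb v_3=(-3,-3,3)$. Then $\vol(\Delta)=72$ and
\[\Delta-\Delta=\{\mb x:\|\mb x\|_\infty\le6,\ \|\mb x\|_1\le12\}.\]
Groemer's lattice $\Gamma$ is generated by $\mb b_1=(6,-1,-1)$, $\mb b_2=(-1,6,-1)$, $\mb b_3=(-1,-1,6)$, and $d(\Gamma)=196$. A vector $\sum m_j\mb b_j$ can lie in $\Delta-\Delta$ only if the $m_j$ differ by at most one. It follows that the only nonzero such vectors are $\pm\mb b_j$, $\pm(\mb b_j+\mb b_k)$ with $j\ne k$, and $\pm(\mb b_1+\mb b_2+\mb b_3)$. All fourteen lie on the boundary.

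Fix a periodic set $\Xi$ admissible for $\Delta$, and center an open axis-parallel cube of side $6$ at each of its points. If the cubes at $\mb p$ and $\mb q$ overlap, their intersection is a box whose sides satisfy
\[a+b+c=18-\|\mb p-\mb q\|_1\le6.\]
The box sits at a corner of each cube. No corner holds two such boxes, since the two neighbors would be at $\ell_1$-distance less than $12$ and would overlap. To each corner of each cube we attach the \emph{triple} $(a,b,c)$ and the volume $V=abc$, with the triple $(0,0,0)$ if the corner is unoccupied. In $\Gamma$, two antipodal corners carry $(2,2,2)$. Each of the other six carries $(4,1,1)$, with the $4$ along the edge that leads to a corner $(2,2,2)$. We call this arrangement and its reflections the \emph{standard patterns}.

Consider an edge of a cube, with triples $(a,b,c)$ and $(a',b',c')$ at its ends, where $a$ and $a'$ are measured along the edge. Put
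\begin{gather*}
t=a+a',\quad g=6-t,\quad u=|b-b'|,\quad v=|c-c'|,\\
\sigma=u+v,\quad \tau=|u-v|,\quad X=6-u,\quad Y=6-v,\\
L=6-\tfrac12(t+\sigma),\qquad W=XY-L^2=tL+\tfrac14(t^2-\tau^2).
\end{gather*}
Note that $L\ge\min(b,b')+\min(c,c')\ge0$. Also $t\le6$: otherwise the two neighbors would overlap and be at $\ell_1$-distance $12-t+\sigma\le24-2t<12$. If both corners are occupied and $\tau<t$, define
\[\varphi=\tfrac g6\bigl(W-(g^2-XY)_+\bigr)_+,\]
where $x_+=\max(x,0)$. Otherwise put $\varphi=0$. Finally, define the \emph{slack} of a cube by
\[s=40-\sum_{\text{corners}}V+\sum_{\text{edges}}\varphi .\]

\begin{lem}\label{void}$d(\Xi)\ge196+\frac12\langle s\rangle$, where $\langle s\rangle$ is the average slack.\end{lem}

\begin{proof}
By inclusion--exclusion, $d(\Xi)$ is at least $216-\frac12\langle\sum V\rangle$ plus the uncovered volume per cube. We show that the latter is at least $\frac12\langle\sum\varphi\rangle$.

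Take an edge with $\varphi>0$, and let $B,B'$ be the neighbors at its ends. Their facing sides are at distance $g$. Their projections along the edge meet in an $X\times Y$ rectangle $S$. The \emph{slab} of $B,B'$ is the box over $S$ between the facing sides. Its \emph{clear set} is the union of the segments that cross it in the direction of the edge without meeting a cube. Let $U$ be the volume of the clear set. Every cube that meets the slab overlaps $B$ or $B'$. We call it a \emph{connector} if it overlaps both.

Suppose a connector has triples $(a,b,c)$ and $(a',b',c')$ with $B$ and $B'$. Then $a+a'=t$. If the two corners were on opposite sides in the second coordinate, we would have $b+b'=12-u$ and $c+c'\ge v$, whence $u-v\ge t$. This contradicts $\tau<t$, and the same applies to the third coordinate. So the two corners are the ends of an edge, with the same value of $\varphi$. The connector blocks a rectangle at a corner of $S$ whose sides sum to at most $L$.

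A cube that overlaps only one of $B,B'$ enters the slab to some depth $h\le g$. It blocks a rectangle at a corner of $S$ whose sides sum to at most $h-r$. At two corners of $S$, which we call \emph{mixed}, $r$ is $u$ for one of $B,B'$ and $v$ for the other. At the remaining two corners, $r$ is $0$ for one and $\sigma$ for the other.

A corner of $S$ without a connector is blocked by at most one neighbor of $B$ and one of $B'$. If both are present, their depths satisfy $h+h'\le g$. Otherwise they would overlap and be at $\ell_1$-distance at most $(6+g-h-h')+(h+h'-\sigma)<12$. Now $g-\min(u,v)=L-\frac12(t-\tau)<L$. Hence the blocked area is at most $L^2/4$ at a mixed corner or at a corner with a connector. At any other corner it is at most $G^2/4$, where $G=\max(g,L)$.

Let $j\le2$ be the number of corners of the last kind, so that there are $k\le4-j$ connectors. Then $U/g\ge XY-(4-j)L^2/4-jG^2/4$. Since $XY\ge L^2$, we get
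\[\frac{4U}{kg}\ge W+\frac j{4-j}(XY-G^2)\ge W-(g^2-XY)_+ .\]
Thus $\varphi/2\le U/(3k)$.

A clear segment is a maximal uncovered segment of its line, and it determines $B$ and $B'$. So the clear sets of different slabs in one direction are disjoint up to null sets. Let each connector claim a fraction $1/(3k)$ of every point of the clear set. There are three directions, so no point is claimed more than once in total, and the lemma follows.
\end{proof}

It remains to show that $s\ge0$. Let $f(x)=x(6-x)^2/4$, so that $V\le f(a)\le8$ at every corner. We will use the identities
\begin{equation}\label{fid}
f(2-\alpha)=8-\tfrac32\alpha^2-\tfrac14\alpha^3,\qquad f(4-\beta)=4+3\beta-\tfrac14\beta^3,
\end{equation}
and, for $-9\le k\le\frac94$,
\[M(k):=\max_{0\le x\le6}\,\bigl(f(x)+kx\bigr)=4+4k+4(1-k/3)^{3/2}.\]
Call an edge \emph{light} if $V+V'\le\frac{37}4+\varphi$, and \emph{heavy} otherwise.

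\begin{lem}\label{edge}On a heavy edge,
\begin{equation}\label{heavy}
\varphi=\tfrac16gW,\qquad W\ge\tfrac{27}2,\qquad V+V'-\varphi\le\tfrac{10}3+\tfrac5{12}W .
\end{equation}
\end{lem}

\begin{proof}
Put $P=V+V'$. As $P>\frac{37}4$, both corners are occupied.

First, $|(b+c)-(b'+c')|<t$. Otherwise we may assume $b'+c'\le g-a$, and then
\[4P\le a(6-a)^2+a'(g-a)^2=tg^2+taa'.\]
For $t\le4$ this is at most $tg^2+t^3/4<35$. For $t\ge4$ we have $a\le g\le t/2$, and it is at most $t^2g\le32$. Both contradict $4P>37$.

Call the pair of triples \emph{crossed} if $(b-b')(c-c')\le0$, and \emph{nested} otherwise. The difference just bounded is $\tau$ in the first case and $\sigma$ in the second. So $\tau<t$ in both cases, and in the nested case $XY\ge6(6-\sigma)>g^2$.

Put $\omega=\frac g6+\frac5{12}$. We claim that
\begin{align}
P&\le\tfrac{10}3+\omega W&&\text{if }t\ge\tfrac52,\label{A1}\\
P&\le9+\tfrac16gW&&\text{if }t\le\tfrac52,\label{A2}\\
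P&\le9+\tfrac14(W+XY-g^2)&&\text{if the pair is crossed.}\label{B}
\end{align}

\emph{Crossed pairs.} Here we use only $P>\frac{37}4$, $\tau<t\le6$, and that each triple sums to at most $6$. Say $b\ge b'$ and $c\le c'$. Increase $b$ and $c'$ linearly until both triples sum to $6$. At the end $\tau=|a-a'|$, so $|X-Y|\le t$ throughout. Therefore $W$ and $XY$ decrease while $P$ increases, and it suffices to treat the final pair.

For that pair, $V=f(a)-a(b-c)^2/4$, likewise for $V'$, and $(b-c)+(c'-b')=\sigma$. By Cauchy--Schwarz,
\[P\le f(a)+f(a')-\frac{aa'\sigma^2}{4t}=P_0-\frac{\kappa\tau^2}4,\]
where
\[P_0=\frac{t\bigl((12-t)^2-\sigma^2\bigr)}{16}=\frac{tL(12-t-L)}4,\qquad \kappa=6-\frac{3t}4-\frac{\sigma^2}{4t}.\]
If $\kappa\le0$, the bound is at most its value at $\tau=t$, which is $f(t)\le8$. So $\kappa>0$ and $P_0>\frac{37}4$. The latter gives $\sigma^2<(12-t)^2-148/t$, and hence
\[\kappa>12-t-\frac{36}t+\frac{37}{t^2}>1,\]
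because $t^3-11t^2+36t-37<0$ on $[0,6]$. Thus $P\le P_0-\tau^2/4$.

Write $W=W_0-\tau^2/4$ with $W_0=tL+t^2/4$. Maximizing over $L$ gives
\[P_0-\omega W_0\le\frac{7t^3-89t^2+361t}{144}<\frac{10}3\qquad(0\le t\le6).\]
If $t\ge\frac52$, then $\omega\le1$ and \eqref{A1} follows. If $t\le\frac52$, then $W_0\le6t-t^2/4<\frac{27}2$, so
\[P-\tfrac16gW\le P_0-\tfrac16gW_0<\tfrac{10}3+\tfrac5{12}\cdot\tfrac{27}2<9.\]
This is \eqref{A2}. Finally, $W+XY=L^2+2tL+\frac12(t^2-\tau^2)$, and maximizing over $L$ again gives
\[P-\tfrac14(W+XY-g^2)\le\frac{t^2(10-t)^2}{16(t+1)}-\frac{t^2}8+\frac{g^2}4 .\]
This is at most $9$, because $t^3-18t^2+54t-48<0$ on $[0,6]$.

\emph{Nested pairs.} Say $b>b'$ and $c>c'$. Transferring length from $a'$ to $a$ increases $P$ and preserves $t$ and $W$. Since $P>8$, $a'$ cannot reach zero, so we may assume $a+b+c=6$.

Now add a common amount $x$ to $b'$ and $c'$. This preserves $\tau$, and makes $W$ linear and $P$ convex in $x$. It is therefore enough to check \eqref{A1} and \eqref{A2} at the two ends of the range of $x$.

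At the upper end, $P>\frac{37}4$, and either the pair is crossed or $a'+b'+c'=6$. In the second case, the crossed pair $(a+v,b,c')$, $(a+u,b',c)$ has the same $t,u,v$, and its value of $P$ is larger by $uvg\ge0$. So both cases have been treated above.

At the lower end, say $c'=0$. Then $P=V\le8$ and $W\ge0$, which gives \eqref{A2}. If $a\le\frac13$, then $V\le3$, which gives \eqref{A1}. Otherwise let $w=|b-c|$. Using $L=\frac12(6-a'+b')$ and $\tau^2\le t\tau\le t(w+b')$, we get
\[W\ge t\bigl(3-\tfrac t4+\tfrac a2-\tfrac w4\bigr)\ge t\bigl(\tfrac32+\tfrac a2-\tfrac w4\bigr)\ge0.\]
Since $\omega t\ge\frac52$ on $[\frac52,6]$ and $M(-\frac54)<\frac{23}4$,
\[V-\omega W\le f(a)-\tfrac54a-\tfrac{15}4-\tfrac14aw^2+\tfrac58w\le2+\frac{25}{64a}<\frac{10}3 .\]
This proves the claim.

To finish, suppose that $XY<g^2$. Then the pair is crossed, and $Z=W+XY-g^2$ satisfies $Z<g^2$ and $\varphi=gZ_+/6$. By \eqref{B},
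\[P-\varphi\le9+\bigl(\tfrac14-\tfrac g6\bigr)_+g^2\le9+\tfrac1{12},\]
and the edge would be light. So $XY\ge g^2$ and $\varphi=gW/6$. Now \eqref{A2} excludes $t\le\frac52$, and \eqref{A1} is the last inequality in \eqref{heavy}. Its left side exceeds $\frac{37}4$, so $W>\frac{27}2$.
\end{proof}

In particular, on a heavy edge,
\begin{equation}\label{slope}
\varphi\ge\tfrac94(3-a)+\tfrac94(3-a'),\qquad V'-\varphi\le\tfrac94a,
\end{equation}
where the second inequality follows from the first and $M(\frac94)=\frac{27}2$.

\begin{lem}\label{claw}
Suppose that the three edges at a corner of volume $V$ satisfy \eqref{heavy}, and let $V_1,V_2,V_3$ be the volumes at their other ends. Then
\[V+\sum_{i=1}^3(V_i-\varphi_i)\le20.\]
Equality holds only if the corner carries $(2,2,2)$ and the other three carry $(4,1,1)$, with the $4$ along the connecting edge.
\end{lem}

\begin{proof}
Write the triple at the corner as $(2-\alpha_1,2-\alpha_2,2-\alpha_3)$. Put
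\[\rho=\sum\alpha_i\ge0,\qquad D=8-V\ge0,\qquad y_i=V_i-\varphi_i-4+3\alpha_i .\]
We must show that $\sum y_i\le D+3\rho$. By \eqref{slope},
\begin{equation}\label{crude}y_i\le\tfrac12+\tfrac34\alpha_i ,\end{equation}
which gives strict inequality if $D>\frac32$. So assume $D\le\frac32$. By \eqref{fid}, $D\ge\frac32\alpha_i^2+\frac14\alpha_i^3$, and hence $-\frac98<\alpha_i<1$.

Fix an edge and drop the index. Let $a'=4-\beta$ and $m=3-W/6\le\frac34$. Then $g=\alpha+\beta\ge0$, and \eqref{fid} and \eqref{heavy} give
\begin{equation}\label{two}
y\le m(\alpha+\beta)-\tfrac14\beta^3,\qquad y\le D+3\alpha-\tfrac76-\tfrac52m .
\end{equation}
If $m\le0$, the first bound gives $y\le\frac14\alpha_+^3$. If $m>0$ and $\beta\ge0$, it gives $y\le m(\alpha+\frac23)$. If $m>0$ and $\beta<0$, convexity in $\beta\in[-\alpha,0]$ gives $y\le\max(m\alpha,\frac14\alpha^3)$. So either $y\le\frac14\alpha_+^3$ or $y\le\frac53m$. In the latter case the second bound gives
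\[y\le z:=\tfrac25\bigl(D+3\alpha-\tfrac76\bigr).\]
Moreover $z\ge\frac14\alpha^3$ when $\alpha\ge\frac25$.

Let $I$ be the set of indices with $\alpha_i\ge\frac25$ or $y_i>\frac14(\alpha_i)_+^3$. Then $y_i\le z_i$ for $i\in I$, and $y_i\le\min(D/7,2/125)$ for $i\notin I$. If $D=0$, then $I$ is empty. There are four cases.
\begin{itemize}
\item If $I=\emptyset$, then $\sum y_i\le\frac37D$.
\item If $I=\{1\}$, then $D-z_1=\frac35D-\frac65\alpha_1+\frac7{15}\ge\frac1{15}>\frac4{125}$, where we used $D\ge\frac32(\alpha_1)_+^2$.
\item If $I=\{1,2\}$, then $z_1+z_2=\frac45D+\frac65(\rho-\alpha_3)-\frac{14}{15}$. For $\alpha_3\ge-\frac79$ we get $\sum y_i\le\frac45D+\frac65\rho+\frac17D$. For $\alpha_3<-\frac79$ we have $D>\frac12$, and \eqref{crude} gives
\[\sum y_i\le\tfrac45D+\tfrac65\rho-\tfrac9{20}\alpha_3-\tfrac{13}{30}<\tfrac45D+\tfrac65\rho+\tfrac1{10}.\]
\item If $I=\{1,2,3\}$, then $\sum y_i\le\frac65(D+\rho)-\frac75$.
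\end{itemize}
In each case $\sum y_i\le D+3\rho$, with equality only if $D=0$ and every $y_i=0$. In that event \eqref{two} forces $m<0$ and $\beta=0$ on each edge, and $V_i=4=f(4)$ determines the triple.
\end{proof}

\begin{lem}\label{cube}
Every cube has $s\ge0$. For each $\theta>0$ there is $c(\theta)>0$ such that $s\ge c(\theta)$ unless the triples of the cube are within $\theta$ of a standard pattern.
\end{lem}

\begin{proof}
Suppose first that two antipodal corners each have three heavy edges. Applying Lemma \ref{claw} twice gives $s\ge0$. The conditions \eqref{heavy} are closed, so the second assertion follows in this case by compactness. We show that in every other case $s\ge\frac1{100}$.

We denote a corner and its volume by the same letter, and write $\Sigma$ for the sum of the eight volumes. The sign $\preceq$ denotes an inequality that holds after nonnegative multiples of the $\varphi$'s are added on the right. In each bound on $\Sigma$ below, every $\varphi$ has total coefficient at most one.

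Given a set of heavy edges, we use \eqref{slope} to subtract $\frac94(3-a)$ from the volume at each end of each edge, where $a$ is the coordinate of that end along the edge. What remains at a corner lying on $j$ of these edges is at most $c_j$, where
\[c_1=\tfrac{27}4,\qquad c_2=M(-\tfrac94)<4.261,\qquad c_3=\tfrac54.\]

\emph{Case 1: some corner $p$ has three heavy edges.} Let its triple be $(a_1,a_2,a_3)$ and its neighbors $x_1,x_2,x_3$. Let $q,y_1,y_2,y_3$ be the antipodes of $p,x_1,x_2,x_3$. We may assume that $qy_3$ is light. Consider the four edges $y_1x_2$, $y_1x_3$, $y_2x_1$, $y_2x_3$.

If each of $y_1,y_2$ lies on a heavy one, then the six corners other than $q,y_3$ are spanned by a heavy tree containing the three edges at $p$. So
\[\Sigma\preceq\tfrac{37}4+\max(c_3+2c_2+3c_1,\ 2c_3+4c_1)<39.3.\]

If all four are light, then for each $i$ the corners other than $p,x_i$ are matched by three light edges. Averaging over $i$ and using Lemma \ref{claw} and $p\le8$,
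\[\Sigma\preceq\tfrac{111}4+p+\tfrac13(x_1+x_2+x_3)\preceq\tfrac{111}4+12=39.75.\]

Otherwise we may assume that both edges at $y_2$ are light and one at $y_1$ is heavy. Using each of the two light edges with weight $\frac12$,
\[\Sigma\preceq\tfrac{37}2+E,\qquad E=p+x_2+y_1+\tfrac12(x_1+x_3).\]
If $y_1x_2$ is heavy, then \eqref{slope} gives
\[E\preceq p+\tfrac98(a_1+a_3)+\tfrac94(a_2-3)+c_2+c_1\le M(\tfrac98)+c_2+c_1<21.49,\]
since $M(\frac98)<10.477$. If $y_1x_3$ is heavy, then what remains of $\frac12x_3$ after subtracting the terms of $px_3$ and $y_1x_3$ is at most $\frac12M(-\frac92)<1$. Hence
\[E\preceq p+\tfrac98a_1+\tfrac94a_2+\tfrac94(a_3-3)+1+c_1\le M(-\tfrac98)+\tfrac{27}4+1+c_1<21.\]

\emph{Case 2: every corner has a light edge.} If the light edges contain a perfect matching, then $\Sigma\preceq37$. Otherwise Hall's condition fails for a set of two or three corners of equal parity. A failing set of three yields a failing set of two of the other parity. So some face has corners $p,o,q,r$, in cyclic order, such that $po$ and $qo$ are the only light edges at $p$ and $q$. Denote the corners of the opposite face by primes. The path $p'prqq'$ is heavy, and $rr'$ is light.

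If $o'p'$ and $o'q'$ are both heavy, we have a heavy hexagon, and the six edges at $o$ and $r'$ are light. Giving these weight $\frac13$ and the hexagon weight $\frac23$, we get $\Sigma\preceq\frac{37}2+4c_2<36$.

Otherwise say $o'q'$ is light. Then $pp'$ forms a perfect matching with the light edges $oq,o'q',rr'$. If $o'p'$ is light, then $qq'$ forms another with $op,o'p',rr'$. If $o'p'$ is heavy, then $r'p'$ is light, and $rq$ forms one with $op,o'q',r'p'$. The path $p'prqq'$ gives $p'+p+q+q'\preceq2c_1+2c_2$, because the two terms it assigns to $r$ have a nonnegative sum. The path $p'prq$ gives the same bound for $p'+p+r+q$. Averaging the two matchings, we get $\Sigma\preceq\frac{111}4+c_1+c_2<39$.
\end{proof}

Lemmas \ref{void} and \ref{cube} give $d(\Xi)\ge196$, and so
\begin{equation}\label{base}\delta_T(\Delta)=\delta_L(\Delta)=\tfrac{18}{49},\end{equation}
in agreement with Zong's conjecture. In the next section we need the finer information contained in the lemmas.

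\section{The bulged tetrahedron}

For small $\eta>0$ put $\lambda=1+\eta$. Let $K_\eta$ be the convex hull of $\Delta$ and the twelve points $\frac\lambda3(2\mb v_i+\mb v_j)$, $i\ne j$. It is a truncated tetrahedron with a pyramid on each triangular face, and
\[\vol(K_\eta)=48\lambda^3+24\lambda^2=72+192\eta+O(\eta^2).\]

\begin{thm}\label{main}As $\eta\to0^+$, both $\delta_L(K_\eta)$ and $\delta_T(K_\eta)$ are equal to
\[\tfrac{18}{49}\bigl(1-\tfrac\eta{84}+o(\eta)\bigr).\]
In particular, the tetrahedron is not a local minimum of $\delta_L$ or of $\delta_T$.\end{thm}

\begin{proof}
Since $\frac{192}{72}-\frac{525}{196}=-\frac1{84}$, we must show that the least mean volume is $196+525\eta+o(\eta)$, both for lattices and for periodic sets.

The body $K_\eta-K_\eta$ is contained in $\{\|\mb x\|_\infty\le6\lambda,\ \|\mb x\|_1\le12+3\eta\}$. Take the lattice generated by the coordinate permutations of $(6\lambda,-1-\frac52\eta,-1-\frac52\eta)$. Its generators have sup norm $6\lambda$. Their pairwise sums have $\ell_1$-norm $12+12\eta$, and their total sum has $\ell_1$-norm $12+3\eta$. So the lattice is admissible for small $\eta$. Its mean volume is $(7+\frac{17}2\eta)^2(4+\eta)=196+525\eta+O(\eta^2)$.

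For the converse, let $\Xi$ be periodic and admissible for $K_\eta$, with $d(\Xi)\le196+525\eta$. Then $\Xi$ is admissible for $\Delta$, and Lemma \ref{void} gives $\langle s\rangle=O(\eta)$. Fix a small $\theta>0$. Call a cube \emph{good} if every cube centered within distance $100$ of it is within $\theta$ of a standard pattern. By Lemma \ref{cube}, the proportion of cubes that are not good is $O(\eta/c(\theta))$. All implied constants are absolute.

Overlapping cubes carry the same triple at opposite corners, and a standard pattern is determined by any one of its corners. So the cubes reached from a good cube through a few overlaps all have the same pattern. After a coordinate reflection, which preserves $K_\eta-K_\eta$, their centers lie within $O(\theta)$ of a translate of $\Gamma$.

\emph{Thin slabs.} Six edges of a good cube join two corners of type $(4,1,1)$. On these, $W-(g^2-XY)=-2+O(\theta)$, so $\varphi=0$. The other six edges have $g=O(\theta)$, and we call their slabs \emph{thin}.

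For a thin slab, we may take $B$ and $B'$ to be centered near $\mb 0$ and $\mb b_1$, so that $S$ is nearly a $5\times5$ square. There are two connectors, near $(4,4,4)$ and $(2,-5,-5)$, and each blocks area $1+O(\theta)$. The other neighbors of $B$ and $B'$ block area $O(\theta)$. Hence the clear set has volume $(23+O(\theta))g$.

Any slab with $\varphi>0$ that meets this one is also thin, and there are boundedly many of them. Removing those in the other two directions leaves a part of the clear set that still has volume $(23+O(\theta))g$. We now modify the accounting in Lemma \ref{void}: each good connector claims one half of this part in place of its former share. Still no point is claimed more than once in total. So $d(\Xi)$ is at least the average of the following contributions. A cube that is not good contributes $196+s/2\ge196$, and a good cube contributes
\[e=216-\tfrac12\sum V+\bigl(\tfrac{23}2+O(\theta)\bigr)\sum g .\]
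The last sum is over its six thin edges.

Let $\rho$ and $\rho'$ denote $6-(a+b+c)$ at corners of type $(2,2,2)$ and $(4,1,1)$ respectively. In the notation of Lemma \ref{claw}, equation \eqref{fid} gives
\begin{align*}
V&=8-4\rho+\rho^2-\textstyle\sum\alpha_i^2-\alpha_1\alpha_2\alpha_3,\\
V_i&\le4-3\alpha_i+\tfrac14\alpha_i^3+3g_i-(4+O(\theta))\rho_i'.
\end{align*}
For small $\theta$, the cubic terms are absorbed by $-\sum\alpha_i^2$. Summing over the eight corners, we obtain
\begin{equation}\label{sharp}
e\ge196+(1-O(\theta))\Bigl(\tfrac72\sum\rho+10\sum g+2\sum\rho'\Bigr),
\end{equation}
where the three sums have two, six and six terms. We bound each in turn.

\emph{Vertex contacts.} The body $K_\eta$ contains $\mb v_0$, and a hexagon in the plane $x+y+z=-3\lambda$ centered at $-\lambda(1,1,1)$. So $K_\eta-K_\eta$ contains all points of the plane $x+y+z=12+3\eta$ near $(4,4,4)$. Hence $\rho\ge3\eta$.

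\emph{Edge contacts.} For $0\le\epsilon\le1$ and $|r|\le1+2\epsilon$, the body $K_\eta$ contains the points $(x_\epsilon,r,r)$ and $(-x_\epsilon,r,-r)$, where $x_\epsilon=3+3\eta(1-\epsilon)$. So $K_\eta-K_\eta$ contains the prism $|x|\le2x_\epsilon$, $|y|+|z|\le2+4\epsilon$. Two centers whose difference is within $O(\theta)$ of $\mb b_1$ therefore have a gap
\[g\ge6\eta(1-O(\theta)).\]
The same holds for $\mb b_2$ and $\mb b_3$.

\emph{The remaining contacts.} Fix one basis $\mb b_1,\mb b_2,\mb b_3$ for each of the four patterns, and reflect so that it is the basis above. Given a good cube centered at $\mb p_\emptyset$, let $\mb p_J$ be the center near $\mb p_\emptyset+\sum_{j\in J}\mb b_j$, for $J\subseteq\{1,2,3\}$. These eight points form a \emph{cell}. Let $\mb e_j$ be the standard basis. Comparing coefficients gives the identity
\[\sum_{\{i,j\}}\ \sum_{J\subseteq\{k\}}\langle\mb e_i+\mb e_j-\mb e_k,\ \mb p_{J\cup\{i,j\}}-\mb p_J\rangle=\sum_j\sum_{J\not\ni j}\langle\mb e_j,\ \mb p_{J\cup\{j\}}-\mb p_J\rangle,\]
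where $k$ is the index other than $i$ and $j$. Each of the six terms on the left is $12+\rho'$ for an overlap of type $(4,1,1)$. Each of the twelve terms on the right is $6+g$ for a gap as above. So the six values of $\rho'$ in a cell sum to at least $72\eta(1-O(\theta))$.

Each such overlap occurs in at most two cells and belongs to two cubes. Summing over the cells whose eight cubes are all good, we find that the total of $\sum\rho'$ over good cubes is at least $72\eta(1-O(\theta))$ times the number of these cells. All but a proportion $O(\eta/c(\theta))$ of the cubes give rise to such a cell.

Averaging \eqref{sharp} now yields
\[d(\Xi)\ge196+\bigl(\tfrac72\cdot6+10\cdot36+2\cdot72\bigr)\,\eta\,\bigl(1-O(\theta)-O(\eta/c(\theta))\bigr).\]
The first bracket equals $525$. Letting $\eta\to0$ and then $\theta\to0$ completes the proof.
\end{proof}

\section{Cones}

A \emph{cone} is the convex hull of a planar convex domain and a point outside its plane.

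\begin{thm}\label{cones}If $K$ is a cone and is not a tetrahedron, then $\delta_L(K)>18/49$. Hence tetrahedra are the only minima of $\delta_L$, and of $\delta_T$, among cones.\end{thm}

\begin{proof}
The second statement follows from the first and \eqref{base}.

Put the apex at the origin. Choose coordinates so that $\mb e_1,\mb e_2,\mb e_3$ span a triangle of largest area in the base $Q$. By maximality, $x_k\le1$ on $Q$. Let $h_k=-\min_Qx_k\ge0$ and $H=h_1+h_2+h_3$. As $Q$ is not a triangle, $H>0$. The triangles erected on the three sides, with apexes attaining these minima, do not overlap. So
\[\vol(K)\ge(1+H)/6.\]
By Sas's theorem \cite{Sas}, the largest triangle has at least $3\sqrt3/(4\pi)$ of the area of $Q$, and therefore $H<\frac32$. It suffices to find an admissible lattice of mean volume less than $\frac{49}{108}(1+H)$.

Call $\zeta=z_1+z_2+z_3$ the \emph{level} of a vector $\mb z$. If $\mb z$ is interior to $K-K$ and $\zeta\ge0$, then $\zeta<1$ and
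\begin{equation}\label{sect}
-h_k-(1-\zeta)<z_k<1+(1-\zeta)h_k\qquad(k=1,2,3).
\end{equation}

Suppose first that $H\le\frac12$ and every $h_k\le\frac13$. For $\{j,k,l\}=\{1,2,3\}$ let $w_{jk}=\frac12(1+h_j+h_k-h_l)$. Then $w_{jk}\ge\frac13$ and $w_{kj}+w_{kl}=1+h_k$. Consider the lattice of vectors
\[z_k=\tfrac13m_k+\sum_{j\ne k}w_{kj}(m_j-m_k),\qquad\mb m\in\mathbb Z^3 .\]
Its matrix is symmetric. One eigenvalue is $\frac13$, and the other two are negative with sum $-\frac73-H$. So its mean volume is at most $\frac{49}{108}(1+\frac37H)^2<\frac{49}{108}(1+H)$.

To check admissibility, take $\mb m\ne\mb0$ with level $\zeta=\frac13\sum m_k$ equal to $0$, $\frac13$ or $\frac23$. The $m_k$ are not all equal. Suppose that one of them, $m_k$, is strictly the largest. Then $n=\sum_j(m_k-m_j)$ is at least $3$, $2$ or $4$ respectively, and
\[z_k\le\tfrac13\zeta-\tfrac79-h_k-\tfrac29(n-2)\le-h_k-(1-\zeta).\]
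Otherwise two of them exceed the third, $m_k$, by the same amount $n$, which is at least $3$, $2$ or $1$ respectively. Then $z_k=\frac13\zeta+(\frac79+h_k)n\ge1+h_k$. In both cases \eqref{sect} fails.

In the remaining cases we use a lattice of two layers, like the one used for symmetric bases in \cite{BK}. Let $r_k=1+h_k$, with $r_3$ the largest. Use the coordinates $(z_1,z_2,\zeta)$, which preserve volume.

At level $0$, take the lattice generated by
\[(\tfrac12r_1,\ r_3-\tfrac12r_1)\quad\text{and}\quad(0,\ r_3-\tfrac12r_1+\tfrac32r_2).\]
Its nonzero points with $z_1=0$ have $|z_2|>r_2$. Those with $z_1=\pm\frac12r_1$ have $|z_1+z_2|\ge r_3$ or $|z_2|>r_2$. The rest have $|z_1|\ge r_1$. So none satisfies \eqref{sect}.

At level $\frac12$, the inequalities \eqref{sect} for $k=1,2$ define a rectangle with half-sides $\frac34r_1$ and $\frac34r_2$. Place the third generator at $(-\frac14r_1,\frac34r_2)$ relative to its center. Relative to this center, each lattice point of that level has $|z_1|\ge\frac34r_1$, or else has $z_1=\pm\frac14r_1$ and $|z_2|\ge\frac34r_2$. Thus the lattice is admissible. Its mean volume is
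\[\tfrac18r_1(3r_2+2r_3-r_1)\le\tfrac1{128}(3r_1+3r_2+2r_3)^2=\tfrac12\Bigl(1+\frac{3H-h_3}8\Bigr)^2 .\]
If $H>\frac12$, this is at most $\frac12(1+\frac13H)^2$, which is less than $\frac{49}{108}(1+H)$ for $\frac12<H<\frac53$. If $H\le\frac12$, then $h_3>\frac13\ge\frac23H$, and it is at most $\frac12(1+\frac7{24}H)^2$. This is less than $\frac{49}{108}(1+H)$ at $H=\frac13$ and at $H=\frac12$, and hence in between.
\end{proof}

\section{Discussion}

The status of the Problem in three dimensions is now as follows.
\begin{itemize}
\item The minima of $\delta_L$ and $\delta_T$ are strictly less than $18/49$, and neither is attained by the tetrahedron or by any other cone (Sections 3 and 4).
\item Among cones, both minima equal $18/49$. This answers two of the eight questions about cones posed in \cite[Section 6]{BK}.
\item Smith's bound $0.538\ldots$ for symmetric solids \cite{Smith}, combined with \cite{RS}, shows that both minima exceed $0.215$.
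\end{itemize}

A packing by translates of $\Delta$ and $-\Delta$ is a union of two translative packings. By \eqref{base}, its density is at most $36/49<\pi/\sqrt{18}$. So the ball is not the worst solid when only translations and inversions are allowed, as Kallus suspected for double lattices \cite{Kallus}. A proof of Ulam's conjecture, that the ball is the worst solid for packing by congruent copies, must therefore use other isometries.

We have not identified the true minimizers, and the following questions remain open.
\begin{itemize}
\item Is there a local minimum of $\delta_L$ close to the tetrahedron, and is it global? The decrease in Theorem \ref{main} is slow, and we have not optimized over $\eta$ or over the shape of the bulge.
\item Do $\delta_L$ and $\delta_T$ have the same minimum in three dimensions? Theorem \ref{main} shows that they agree to first order along the family $K_\eta$.
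\item Is the simplex a local minimum of $\delta_L$ in any dimension above three? Our argument depends on knowing its densest packing.
\end{itemize}

\end{document}
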